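# Global Schrödinger map flows to symplectic and nearly Kähler manifolds with small energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Schrödinger map flows from $\mathbb R^2$ with small energy are globally regular and scatter when the target is a compact quasi-Kähler manifold. This class contains every closed symplectic manifold with any compatible almost complex structure, as well as the nearly Kähler six-sphere. The flow extends continuously to the energy space. The new difficulty, compared with Kähler targets, is a quadratic derivative nonlinearity whose coefficients depend on the map. We freeze these coefficients by dynamical separation in a caloric gauge, and we show that the frozen interaction is nonresonant.

## 1. Introduction

Let $(\mathcal N,J,h)$ be a compact almost Hermitian manifold of real dimension $2n$, with Levi-Civita connection $\nabla$. A Schrödinger map flow (SMF) from the plane is a solution $u:\mathbb R\times\mathbb R^2\to\mathcal N$ of
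$$\partial_tu=J\tau(u),\qquad \tau(u)=\nabla_j\partial_ju,\qquad u|_{t=0}=u_0. \tag{1.1}$$
Embed $\mathcal N$ isometrically in $\mathbb R^K$, and let $\pi_p$ be the orthogonal projection onto $T_p\mathcal N$. With the skew matrix $\mathbb J(p)=J_p\pi_p$, the equation reads
$$\partial_tu=\mathbb J(u)\Delta u. \tag{1.2}$$
The energy $E(u)=\frac12\int|\partial_xu|^2dx$ is conserved. It is also invariant under the scaling $u(\lambda^2t,\lambda x)$, so the problem is energy critical.

Ding and Wang [DW1] introduced (1.1) for symplectic targets, where it is the Hamiltonian flow of $E$. For $\mathbb S^2$ it is the Heisenberg ferromagnet. For $\mathbb S^6$ it is $u_t=u\times\Delta u$ with the octonionic cross product; see Ding–Zhong [DZ].

We review some work on the Cauchy problem. For Kähler targets, local existence is due to Sulem–Sulem–Bardos [SSB], Ding–Wang [DW2] and McGahagan [Mc]. Small data in critical Sobolev spaces were treated for $\mathbb S^2$ by Bejenaru–Ionescu–Kenig [BIK] in dimensions $d\ge4$, and by Bejenaru–Ionescu–Kenig–Tataru [BIKT] for $d\ge2$. Tataru [KTV] asked for the same result for compact Kähler targets, and Li [L1, L2] proved it. See also Dodson–Marzuola [DM]. Scattering can fail for $\mathbb S^2$ below the energy of the first harmonic map, by recent work of Wei [W] and Chung–Han [CH].

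All of these results use $\nabla J=0$. Without this condition the classical energy estimate loses a derivative. Chihara [C] overcame the loss and proved short-time existence on closed domains. To our knowledge, global existence from the plane has remained open for non-Kähler targets, even for small smooth data. We settle this problem for all closed symplectic targets, assuming only that the energy is small.

### 1.1 Main results

The manifold $\mathcal N$ is *quasi-Kähler* if
$$\nabla_{JX}J=-J\,\nabla_XJ\qquad\text{for all }X\in T\mathcal N. \tag{1.3}$$
This holds if $\omega=h(J\cdot,\cdot)$ is closed, and also if $\mathcal N$ is nearly Kähler [GH]. For $Q\in\mathcal N$, let $H^m_Q$ be the set of maps $u:\mathbb R^2\to\mathcal N$ with $u-Q\in H^m$. Let $\mathcal H_Q=\bigcap_mH^m_Q$.

**Theorem 1.1.** *Let $\mathcal N$ be a compact quasi-Kähler manifold. There is $\epsilon_*>0$ such that every $u_0\in\mathcal H_Q$ with $\|\partial_xu_0\|_{L^2}<\epsilon_*$ generates a unique global solution $u\in C(\mathbb R;\mathcal H_Q)$ of (1.1). For all $m\ge1$,*
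$$\|\partial_xu\|_{L^4_{t,x}}\lesssim\|\partial_xu_0\|_{L^2},\qquad \sup_{t\in\mathbb R}\|u(t)-Q\|_{H^m}\le C_m(\|u_0-Q\|_{H^m}). \tag{1.4}$$
*Moreover, there are $f_\pm\in H^1(\mathbb R^2;T_Q\mathcal N)$ such that*
$$\lim_{t\to\pm\infty}\Big(\|u(t)-Q\|_{L^\infty}+\|\partial_x(u(t)-e^{tJ_Q\Delta}f_\pm)\|_{L^2}\Big)=0. \tag{1.5}$$

**Theorem 1.2.** *Any two solutions given by Theorem 1.1 satisfy*
$$\sup_{t\in\mathbb R}\|u(t)-\tilde u(t)\|_{L^2}\lesssim\|u_0-\tilde u_0\|_{L^2}. \tag{1.6}$$
*The solution map extends uniquely to a jointly continuous, energy-preserving flow on $\{u_0\in H^1_Q:\|\partial_xu_0\|_{L^2}<\epsilon_*\}$, with the $H^1$ topology.*

**Remark 1.1.** The constant $\epsilon_*$ does not depend on $m$. The theorems apply to symplectic manifolds that admit no Kähler structure, such as the Kodaira–Thurston manifold, and to $\mathbb S^6$.

**Remark 1.2.** We do not treat almost Hermitian targets that violate (1.3). For those, equation (1.10) below contains terms of the type $\phi\,\partial\bar\psi$, which have three-wave resonances.

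### 1.2 Caloric gauge and heat flows

Put
$$S(X,Y)=\tfrac12J(\nabla_XJ)Y,\qquad \widehat\nabla_XY=\nabla_XY-S(X,Y).$$
The operator $\nabla_XJ$ is skew and anticommutes with $J$. Hence $\widehat\nabla$ preserves $h$ and $J$, and $\nabla_XJ=-2JS(X,\cdot)$. Condition (1.3) gives $S(JX,Y)=S(X,JY)=-JS(X,Y)$. In a unitary frame, where $J$ is multiplication by $i$, this means
$$S(f,g)^c=\sum_{a,b}S^c_{ab}\,\overline{f^a}\;\overline{g^b}. \tag{1.7}$$
Let $R$ and $\widehat R$ be the curvatures of $\nabla$ and $\widehat\nabla$.

Let $I$ be a compact interval, and let $u\in C(I;\mathcal H_Q)$ solve (1.1) with small energy. Let $v(s,t,x)$ solve the harmonic map heat flow $\partial_sv=\tau(v)$, $v|_{s=0}=u$. Fix a unitary frame $\mathbf e^\infty$ of $T_Q\mathcal N$. We adapt Tao's gauge [T] to $\widehat\nabla$.

**Definition 1.1.** The *caloric gauge* is the unitary frame $\mathbf e$ of $v^*T\mathcal N$ such that $\widehat\nabla_s\mathbf e=0$ and $\mathbf e\to\mathbf e^\infty$ as $s\to\infty$.

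For $\alpha\in\{s,t,1,2\}$, let $\psi_\alpha\in\mathbb C^n$ be the coordinates of $\partial_\alpha v$, and let $D_\alpha=\partial_\alpha+A_\alpha$ represent $\widehat\nabla_\alpha$. Thus $A_s=0$. We write $\psi=(\psi_1,\psi_2)$ and $A=(A_1,A_2)$. Tensors and their components in the frame are denoted by the same letter.

**Proposition 1.1.** *The caloric gauge exists and is unique. The coefficients $A_t$, $A$ and their spatial derivatives are bounded, and*
$$A_\alpha(s)=-\int_s^\infty\widehat R(\psi_s,\psi_\alpha)\,ds'. \tag{1.8}$$

This is proved in Section 3.1. The linearization of (1.1) is
$$\nabla_t\phi=J\big(\nabla_j\nabla_j\phi+R(\phi,\partial_ju)\partial_ju\big)+(\nabla_\phi J)\tau(u). \tag{1.9}$$
In particular, $\partial_1u$ and $\partial_2u$ solve it.

**Lemma 1.1.** *In the caloric gauge at $s=0$, equation (1.9) becomes*
$$(iD_t+D_jD_j)\phi=-2S(\psi_j,D_j\phi)-2S(D_j\psi_j,\phi)+2S(\phi,D_j\psi_j)+\mathcal C(\psi_j,\psi_j,\phi), \tag{1.10}$$
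*where $\mathcal C$ is a smooth real-trilinear tensor on $\mathcal N$.*

*Proof.* Modulo cubic terms we have
$$\nabla_j\nabla_j\phi=D_jD_j\phi+2S(\psi_j,D_j\phi)+S(D_j\psi_j,\phi),$$
$$\nabla_t\phi=D_t\phi-iS(D_j\psi_j,\phi),\qquad(\nabla_\phi J)\tau(u)=-2iS(\phi,D_j\psi_j).$$
Insert these in (1.9) and multiply by $i$. ∎

### 1.3 Function spaces

Let $L=i\partial_t+\Delta$. For $f\in C(I;L^2)$, set
$$\|f\|_{V^2}=\sup_t\|f(t)\|_{L^2}+\sup_{t_0<\dots<t_N}\Big(\sum_j\|e^{-it_{j+1}\Delta}f(t_{j+1})-e^{-it_j\Delta}f(t_j)\|_{L^2}^2\Big)^{1/2}.$$
Let $\mathcal D_k$ be the space of $f\in C(I;L^2)$ with $Lf\in L^1_tL^2_x$ and spatial Fourier support in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. On $\mathcal D_k$ define
$$\mathfrak m(f)=\|f\|_{V^2}+\sup_{y\in\mathbb R^2}\|Lf(t,x)\,f(t,x+y)\|_{L^1_{t,x}}^{1/2},$$
$$\|f\|_{X_k}=\inf\Big\{\sum_{\nu=1}^N\mathfrak m(f_\nu):f=\sum_{\nu=1}^Nf_\nu,\ f_\nu\in\mathcal D_k\Big\}.$$
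The solution norm, the source norms and a norm for low-frequency factors are
$$\|\phi\|_X^2=\sum_k\|P_k\phi\|_{X_k}^2,\qquad \|F\|_{N_k}=\sup_{\|z\|_{X_k}\le1}\|Fz\|_{L^1},\qquad \|w\|_{\mathcal M}=\sup_k\sup_{\|z\|_{X_k}\le1}2^{k/2}\|wz\|_{L^2}.$$
The $X$ norm of a vector-valued function is taken componentwise. All these norms are invariant under spatial translations, and $\mathfrak m(\kappa*_xf)\le\|\kappa\|_{L^1}\mathfrak m(f)$. The norms $N_k$ and $\mathcal M$ are monotone in the absolute value of the function.

### 1.4 Overview of the proof

*The main difficulty.* For Kähler targets $S=0$, and (1.10) is cubic. For our targets it has quadratic terms carrying a derivative. Their coefficients $S^c_{ab}$ depend on the map and on the frame, and they are not small.

**Step 1.** By (1.7), both factors in every quadratic term are conjugated. Such a product of two free waves has its Fourier support far from the characteristic paraboloid. In Section 2 we use this to prove a critical estimate, provided the coefficient is *almost constant* on each parabolic scale.

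**Step 2.** In Section 3 we propagate the norm $\mathcal M$ and several Lebesgue norms along the heat flow. This controls the connection.

**Step 3.** We show that $S^c_{ab}$ is almost constant, using the dynamical separation
$$S^c_{ab}(0)=S^c_{ab}(s)-\int_0^s\big(\widehat\nabla_{\psi_s}S\big)^c_{ab}\,ds',\qquad s\sim2^{-2k}. \tag{1.11}$$

**Step 4.** In Section 4 we close a bootstrap for (1.10) in $X$. In Section 5 we iterate over covariant derivatives. The theorems follow in Section 6.

### 1.5 Main ideas

The starting point is Li's idea [L1]. In the caloric gauge, a tensor of the target equals a frozen part plus an integral of $\psi_s$, and parabolic decay controls that integral. Li freezes the curvature at $s=\infty$. We freeze $S$ at the heat time matched to each interaction. We also need regularity in $t$, because nonresonance concerns temporal frequencies. We obtain it from the tension field $\psi_t-i\psi_s$, which also appears in [L1].

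A second ingredient is the elementary product estimate (3.7) for $\mathcal M$. It controls the quadratic terms that $S$ creates in the gauged heat equation, using only pointwise bounds on the tensors.

Several tools come from elsewhere. The bilinear identity in Appendix A is due to Planchon–Vega [PV]. Such identities were applied to Schrödinger maps by Smith [S2] and Dodson–Smith [DS], and to the Ishimori system by Zhang–Zhou [ZZ]. The pairing of $Lf$ with translates of $f$ follows Ifrim–Tataru [IT]. For the nonresonance of conjugated quadratic terms with constant coefficients, see [Co, IKO].

**Notations.** The index $j$ is summed over $1,2$ when repeated in a differential expression, and $\partial$ denotes spatial derivatives. Fix a smooth even function $\chi$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The projection $P_{\le k}$ has symbol $\chi(2^{-k}|\xi|)$, and $P_k=P_{\le k}-P_{\le k-1}$. Space-time norms are taken over $I\times\mathbb R^2$, and $L^qL^r=L^q_tL^r_x$. Implicit constants never depend on $I$. For $t_0\in I$, set
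$$\mathcal IF=-i\int_{t_0}^te^{i(t-t')\Delta}F(t')\,dt'.$$

## 2. Preliminaries

### 2.1 Linear estimates

We use the following standard facts about $V^2$; see [HHK, Section 2]. Let $\Pi_\Lambda$ have symbol $\chi((\tau+|\xi|^2)/\Lambda)$. For functions on $\mathbb R\times\mathbb R^2$,
$$\|f\|_{L^4}+\|\Pi_\Lambda f\|_{V^2}+\Lambda^{1/2}\|(1-\Pi_\Lambda)f\|_{L^2}\lesssim\|f\|_{V^2}. \tag{2.1}$$
A function on $I$ can be continued by free waves without changing its $V^2$ norm. By almost orthogonality, therefore,
$$\|\phi\|_{L^\infty L^2}+\|\phi\|_{L^4}\lesssim\|\phi\|_{V^2}\lesssim\|\phi\|_X. \tag{2.2}$$
Clearly $\|e^{it\Delta}f\|_X\lesssim\|f\|_{L^2}$.

**Proposition 2.1.**

*(i) If $P_kF\in L^1L^2$, then $\|\mathcal IP_kF\|_{X_k}\lesssim\|P_kF\|_{N_k}$. Consequently,*
$$\|\mathcal IF\|_X\lesssim\|F\|_{L^{4/3}+L^1L^2}.$$

*(ii) If $H\in L^2(\mathbb R^3)$ has Fourier support in $\{\tau+|\xi|^2\ge\Lambda\}$ with $\Lambda>0$, then $\|\mathcal IH\|_X\lesssim\Lambda^{-1/2}\|H\|_{L^2}$.*

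*(iii) If $I\subset I'$, then*
$$\|\phi\|_{X(I)}\le\|\phi\|_{X(I')}\le\|\phi\|_{X(I)}+C\|L\phi\|_{L^1(I'\setminus I;L^2)}.$$

*Proof.* (i) Let $g=\mathcal IP_kF$ and $\nu=\|P_kF\|_{N_k}$. Take a partition into intervals $I_j$, and let $z_j$ be the increment of $e^{-it\Delta}g$ over $I_j$. Put $z=\sum_j\chi_j(t)e^{it\Delta}z_j$, where $\chi_j$ is a trapezoidal approximation of $1_{I_j}$ supported in $I_j$. Since $\int|\chi_j'|\le2$, we have $\mathfrak m(z)^2\lesssim\sum\|z_j\|_{L^2}^2$. Letting $\chi_j\to1_{I_j}$ gives
$$\sum_j\|z_j\|_{L^2}^2\le\liminf\|P_kF\cdot z\|_{L^1}\lesssim\nu\Big(\sum_j\|z_j\|_{L^2}^2\Big)^{1/2}.$$
As $g(t_0)=0$, it follows that $\|g\|_{V^2}\lesssim\nu$. Then $\mathfrak m(g)\lesssim\nu+(\nu\,\mathfrak m(g))^{1/2}$, so $\mathfrak m(g)\lesssim\nu$.

By (2.1), the $N_k$ norm is bounded by both the $L^{4/3}$ norm and the $L^1L^2$ norm. In each of these spaces $\sum_k\|P_kF\|^2\lesssim\|F\|^2$. This gives the second claim.

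(ii) Solve $Lg=P_kH$ on $\mathbb R^3$ by dividing by the symbol, and let $\tilde g=e^{-it\Delta}g$. Then
$$\Lambda\|\tilde g\|_{L^2}+\|\partial_t\tilde g\|_{L^2}\lesssim\|P_kH\|_{L^2}.$$
The squared increment of $\tilde g$ over any interval is at most a constant times the integral of $\Lambda\|\tilde g\|_{L^2_x}^2+\Lambda^{-1}\|\partial_t\tilde g\|_{L^2_x}^2$ over that interval. For intervals shorter than $\Lambda^{-1}$ this is the Cauchy–Schwarz inequality. For longer intervals it is the trace inequality at each endpoint, which also bounds $\sup_t\|\tilde g\|_{L^2_x}$.

The second term of $\mathfrak m(g)^2$ is at most $\|P_kH\|_{L^2}\|g\|_{L^2}$. Hence $\mathfrak m(g)\lesssim\Lambda^{-1/2}\|P_kH\|_{L^2}$. Subtract a free wave to obtain $\mathcal IP_kH$, and sum the squares over $k$.

(iii) Restriction does not increase $\mathfrak m$, and continuation by free waves preserves it. The difference between $\phi$ and the continuation of $\phi|_I$ is $\mathcal I(1_{I'\setminus I}L\phi)$, to which (i) applies. ∎

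The next lemma is proved in Appendix A.

**Lemma 2.1.** *For $f\in\mathcal D_l$ and $g\in\mathcal D_k$,*
$$\|fg\|_{L^2}\lesssim2^{-|k-l|/2}\|f\|_{X_l}\|g\|_{X_k}.$$
*In particular, $\|f\|_{\mathcal M}\lesssim2^{l/2}\|f\|_{X_l}$.*

### 2.2 The nonresonant quadratic estimate

**Definition 2.1.** A function $\mathcal T\in L^\infty(I\times\mathbb R^2)$ is *almost constant* if for every $k\in\mathbb Z$ there is a function $\mathcal T_k$ on $\mathbb R^3$, with Fourier support in $\{|\xi|\le2^{k-9},\ |\tau|\le2^{2k-9}\}$, such that
$$\|\mathcal T_k\|_{L^\infty(\mathbb R^3)}\lesssim1,\qquad\|\mathcal T-\mathcal T_k\|_{L^4+L^2L^\infty}\lesssim2^{-k}.$$

**Proposition 2.2.** *If $\mathcal T$ is almost constant, $f\in X$ and $g\in X\cap L^\infty H^1$, then*
$$\|\mathcal I(\mathcal T\,\bar f\,\partial\bar g)\|_X\lesssim\|f\|_X\|g\|_X.$$

*Proof.* The map $P_k\mathcal I$ is continuous from $L^1_{t,x}$ to $X_k$. By Fatou's lemma, we may replace $f$ and $g$ by finite sums of their dyadic pieces.

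Group the interactions according to the larger frequency $2^k$. Each group consists of two terms of the form $2^k\mathcal T\bar p\,\bar q$, with
$$(p,q)=(P_{\le k}f,\ 2^{-k}\partial P_kg)\qquad\text{or}\qquad(p,q)=(2^{-k}\partial P_{\le k-1}g,\ P_kf).$$
In both cases $p=\sum_{l\le k}p_l$, with $\|p_l\|_{X_l}\lesssim\alpha_l$ and $\|q\|_{X_k}\lesssim\beta_k$. Here $\alpha,\beta$ are the sequences of dyadic norms of $f,g$, in one order or the other.

**Step 1. Freezing the coefficient.** By Lemma 2.1,
$$\|2^k(\mathcal T-\mathcal T_k)\bar p\,\bar q\|_{L^{4/3}+L^1L^2}\lesssim\sum_{l\le k}2^{(l-k)/2}\alpha_l\beta_k.$$
The sum over $k$ is $O(\|f\|_X\|g\|_X)$. By Proposition 2.1(i), we may replace $\mathcal T$ by $\mathcal T_k$.

**Step 2. The frozen interaction.** We claim that for any $p\in V^2$,
$$\|\mathcal I(2^k\mathcal T_k\bar p\,\bar q)\|_X\lesssim\|p\|_{V^2}\|q\|_{V^2}. \tag{2.3}$$
Continue $p$ and $q$ to $\mathbb R$ by free waves. With $\Pi=\Pi_{2^{2k-10}}$, write
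$$pq=(1-\Pi)p\cdot q+\Pi p\cdot(1-\Pi)q+\Pi p\cdot\Pi q.$$
In the first two terms, (2.1) places one factor in $L^2$ with a gain $2^{-k}$, and the other factor in $L^4$. These terms are acceptable in $L^{4/3}$.

The remaining term $H=2^k\mathcal T_k\overline{\Pi p}\;\overline{\Pi q}$ satisfies $\|H\|_{L^2}\lesssim2^k\|p\|_{V^2}\|q\|_{V^2}$. The temporal frequencies of $\Pi p$ are at most $2^{2k-9}$. Those of $\Pi q$ are at most $-2^{2k-2}+2^{2k-9}$. Both factors are conjugated, so on the Fourier support of $H$,
$$\tau\ge2^{2k-2}-3\cdot2^{2k-9}\ge2^{2k-3}.$$
Proposition 2.1(ii) now gives (2.3).

**Step 3. Summation.** Apply (2.3) separately to $\sum_{l\le k-5}p_l$ and to $\sum_{k-5<l\le k}p_l$. The first contribution has spatial frequency comparable to $2^k$ and norm $O(\|\alpha\|_{\ell^2}\beta_k)$, so it sums by almost orthogonality. The second has norm $O(\beta_k\sum_{k-5<l\le k}\alpha_l)$, so it sums by Cauchy–Schwarz. ∎

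## 3. Estimates along the heat direction

### 3.1 Bounds at the energy level

We recall the small-energy theory of the heat flow; see [St], [S1] and [L1, Section 2].

**Lemma 3.1.** *Let $\epsilon$ be small, $u\in\mathcal H_Q$ and $\|\partial u\|_{L^2}\le\epsilon$. Then the heat flow $v$ exists in $C([0,\infty);\mathcal H_Q)$, depends smoothly on its data, and has nonincreasing energy. For $m\ge0$ and $2\le r\le\infty$,*
$$\|\partial^{m+1}v(s)\|_{L^r}\lesssim_m\epsilon\,s^{-\frac{m+1}2+\frac1r}.$$

We also use the usual interior estimate for parabolic systems. Suppose that $(\partial_s-\Delta)f=a\cdot\partial f+bf$, where $|\partial^ma|\lesssim_ms^{-(m+1)/2}$ and $|\partial^mb|\lesssim_ms^{-(m+2)/2}$. Then
$$|\partial^mf(s,x)|^2\lesssim_ms^{-m-2}\int_{s/2}^s\int_{|y|\le\sqrt s}|f(s',x+y)|^2\,dy\,ds'. \tag{3.1}$$

Each field $\partial_\alpha v$ solves the linearized heat equation
$$\mathbf Lf:=\nabla_sf-\nabla_j\nabla_jf-R(f,\partial_jv)\partial_jv=0. \tag{3.2}$$

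*Proof of Proposition 1.1.* Lemma 3.1 gives $\|v-Q\|_{L^2}\le\|u-Q\|_{L^2}+C\epsilon s^{1/2}$. Since $\|w\|_{L^\infty}^2\lesssim\|w\|_{L^2}\|\partial^2w\|_{L^2}$, we get $\|v-Q\|_{L^\infty}\lesssim\epsilon$ for large $s$. For such $s$, the extrinsic heat equation yields
$$\frac d{ds}\|v-Q\|_{L^2}^2\le-\|\partial v\|_{L^2}^2.$$
Hence $\|v-Q\|_{L^2}$ is bounded. By monotonicity of the energy, $\|\partial v\|_{L^2}=O(s^{-1/2})$. Applying Lemma 3.1 from time $s/2$ gives
$$\|\partial^m(v-Q)\|_{L^\infty}\le C_m(\|u-Q\|_{L^2})\,s^{-(m+1)/2},\qquad s\ge1. \tag{3.3}$$

In particular, $\|\partial v\|_{L^\infty}^2$ is integrable over $(0,\infty)$. The energy estimate for (3.2) then bounds $\|\partial_tv\|_{L^2}$ uniformly in $s$. By (3.1), $\|\partial^m\partial_tv\|_{L^\infty}=O(s^{-(m+1)/2})$.

For large $s$, write $\widehat\nabla_s\mathbf e=0$ in a fixed unitary frame field near $Q$. This is a linear ODE in $s$. Its coefficient, and the derivatives of that coefficient in $x$ and $t$, are $O(s^{-3/2})$. So there is a unique solution with limit $\mathbf e^\infty$, and $A_\alpha\to0$ as $s\to\infty$. Parallel transport extends the frame to $s=0$.

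Integrating $\partial_sA_\alpha=\widehat R(\psi_s,\psi_\alpha)$ gives (1.8). The boundedness of $A_\alpha$ and its spatial derivatives follows from the same decay. ∎

If $\mathcal T$ is a component of a smooth tensor on $\mathcal N$, then
$$|\partial_\alpha\mathcal T|\lesssim|\psi_\alpha|+|A_\alpha|. \tag{3.4}$$

**Lemma 3.2.** *Let $\|\partial u\|_{L^\infty L^2}\le\epsilon$. For $m\ge0$ and $2\le r\le\infty$,*
$$\|\partial^m\psi\|_{L^r_x}+s^{1/2}\|\partial^m\psi_s\|_{L^r_x}+\|\partial^mA\|_{L^r_x}\lesssim_m\epsilon\,s^{-\frac{m+1}2+\frac1r},$$
*where the term $A$ is omitted if $(m,r)=(0,2)$.*

*Proof.* The covariant derivatives $D^m\psi$ and $D^m\psi_s$ obey these bounds by Lemma 3.1. We argue by induction on $m$, writing $\partial=D-A$. The function $\partial^m\widehat R(\psi_s,\psi_j)$ is bounded by products of covariant derivatives of $\psi_s,\psi$ and of $\partial^aA$ with $a<m$. Put the factor containing $\psi_s$ in $L^r$ and the others in $L^\infty$. The result is $O(\epsilon^2s^{-(m+3)/2+1/r})$, which we integrate in (1.8). The bounds for $\partial^m\psi$ and $\partial^m\psi_s$ follow in the same way. ∎

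In the frame, $\nabla_\alpha=\partial_\alpha+B_\alpha$ with $B_\alpha=A_\alpha+S(\psi_\alpha,\cdot)$. Thus (3.2) becomes
$$(\partial_s-\Delta)f=\partial_j(a_jf)+bf, \tag{3.5}$$
with the real-linear coefficients
$$a_j=2B_j,\qquad b=-\partial_jB_j+B_jB_j-B_s+R(\cdot,\psi_j)\psi_j.$$
By Lemma 3.2, with the same exception for $a$,
$$\|\partial^ma\|_{L^r_x}+s^{1/2}\|\partial^mb\|_{L^r_x}\lesssim_m\epsilon\,s^{-\frac{m+1}2+\frac1r}. \tag{3.6}$$

### 3.2 A linear parabolic lemma

Let $Y$ be $\mathcal M$, or $L^qL^r$ with $q,r\ge2$. These norms are translation invariant. They are also 2-convex: if $|f|^2\le\int|g_\omega|^2d\nu(\omega)$, then $\|f\|_Y^2\le\int\|g_\omega\|_Y^2\,d\nu(\omega)$. The Cauchy–Schwarz inequality gives
$$|e^{\theta\Delta}(bf)|^2\le(4\pi\theta)^{-1}\|b\|_{L^2_x}^2\;e^{\theta\Delta}|f|^2.$$
Therefore
$$\|e^{\theta\Delta}(bf)\|_Y\lesssim\theta^{-1/2}\|b\|_{L^\infty L^2}\|f\|_Y. \tag{3.7}$$

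Define
$$[f]_{Y,\gamma}=\Big(\int_0^\infty s^\gamma\|f(s)\|_Y^2\,\frac{ds}s\Big)^{1/2}.$$
For $\alpha,\beta<1$, the operator
$$c\longmapsto s^{\alpha+\beta-1}\int_0^s(s-s')^{-\alpha}s'^{-\beta}c(s')\,ds' \tag{3.8}$$
is an integrable average of dilations. Hence it is bounded on $L^2(ds/s)$ and on $L^\infty$.

**Lemma 3.3.** *Let $\mathcal Kf=\int_0^se^{(s-s')\Delta}(\partial_j(a_jf)+bf)\,ds'$. Suppose that $f=f^0+\mathcal Kf$, and that $f$ is bounded in $L^\infty L^2$ on bounded intervals of $s$. Then*
$$[f]_{Y,\gamma}\lesssim_\gamma[f^0]_{Y,\gamma}\quad(\gamma=\tfrac14,\tfrac12),\qquad\sup_s\|f\|_Y\lesssim\sup_s\|f^0\|_Y.$$
*If $f$ solves (3.5), then for all $\gamma$, all $m$ and $2\le r\le\rho$,*
$$[\partial^mf]_{Y,\gamma+m}\lesssim[f]_{Y,\gamma},\qquad[f]_{L^qL^\rho,\,\gamma+\frac2r-\frac2\rho}\lesssim[f]_{L^qL^r,\gamma}. \tag{3.9}$$
*The analogous bounds with suprema in $s$ also hold.*

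*Proof.* By (3.6) and (3.7),
$$\|\mathcal Kf(s)\|_Y\lesssim\epsilon\int_0^s(s-s')^{-1/2}s'^{-1/2}\|f(s')\|_Y\,ds'.$$
By (3.8), $\mathcal K$ has norm $O(\epsilon)$ in each of the stated norms. Taking $Y=L^\infty L^2$ shows that $f=\sum_{\nu\ge0}\mathcal K^\nu f^0$. The first two bounds then follow from Fatou's lemma. The bounds (3.9) follow from (3.1), 2-convexity and Young's inequality. ∎

### 3.3 Parabolic estimates for the differential fields

From now on we assume that $u\in C(I;\mathcal H_Q)$ solves (1.1), and that
$$\|\partial u\|_{L^\infty L^2}\le\epsilon,\qquad\|\psi|_{s=0}\|_{X(I)}\le\epsilon. \tag{3.10}$$
Let $W=\psi_t-i\psi_s$. By (1.1), $W|_{s=0}=0$. The symbol $c(s)$ denotes any function with $\|c\|_{L^2(ds/s)}\lesssim\epsilon$.

**Lemma 3.4.** *For $(Y,\gamma)=(\mathcal M,\frac12)$, $(L^4L^8,\frac14)$ and $(L^\infty L^4,\frac12)$,*
$$[\psi]_{Y,\gamma}+[\psi_s]_{Y,\gamma+1}\lesssim\epsilon. \tag{3.11}$$
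*Moreover,*
$$\sup_s\|\psi\|_{L^4}+[\psi_s]_{L^4,1}\lesssim\epsilon,\qquad[W]_{L^2L^4,\frac12}\lesssim\epsilon^2. \tag{3.12}$$

*Proof.* **Step 1.** By Lemma 2.1 or Bernstein's inequality,
$$s^{\gamma/2}\|e^{s\Delta}\psi(0)\|_Y\lesssim\sum_k(2^{2k}s)^{\gamma/2}(1+2^{2k}s)^{-2}\|P_k\psi(0)\|_{X_k}.$$
By Schur's test, the right side is a function $c(s)$. Lemma 3.3 gives the bound for $\psi$ in (3.11). By (2.2), it also gives $\sup_s\|\psi\|_{L^4}\lesssim\epsilon$. Since $\psi_s=\partial_j\psi_j+B_j\psi_j$ and $|B_j|\lesssim\epsilon s^{-1/2}$, the bound for $\psi_s$ in (3.11) follows from (3.9).

**Step 2.** As in Step 1, $[\partial e^{s\Delta}\psi(0)]_{L^4,1}\lesssim\epsilon$. Use (3.6) with $r=8/3$, together with the $L^4L^8$ bounds for $\psi$ and $\partial\psi$. This gives
$$\|\partial_j(a_j\psi)+b\psi\|_{L^4L^2}\lesssim\epsilon s^{-3/4}c(s).$$
The operator $\partial e^{\theta\Delta}$ maps $L^2_x$ to $L^4_x$ with norm $O(\theta^{-3/4})$. Duhamel's formula and (3.8) therefore give $[\partial\psi]_{L^4,1}\lesssim\epsilon$. Also,
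$$\|B_j\psi_j\|_{L^4}\le\|B_j\|_{L^\infty L^8}\|\psi_j\|_{L^4L^8}\lesssim s^{-1/2}c(s).$$
Thus $[\psi_s]_{L^4,1}\lesssim\epsilon$.

**Step 3.** We have $\mathbf L\partial_tv=\mathbf L\partial_sv=0$ and $\nabla_j\partial_jv=\partial_sv$. The product rule gives
$$\mathbf L(\partial_tv-J\partial_sv)=2\nabla_j\big((\nabla_{\partial_jv}J)\partial_sv\big)-2(\nabla_{\partial_sv}J)\partial_sv+O(|\partial v|^2|\partial_sv|).$$
Hence $W=W^0+\mathcal KW$, where $W^0=\int_0^se^{(s-s')\Delta}(\partial_jG_j+H)\,ds'$ and
$$|G|\lesssim|\psi||\psi_s|,\qquad|H|\lesssim|\psi_s|^2+(|\psi|+|A|)|\psi||\psi_s|.$$

First, $\|G\|_{L^2}\lesssim\epsilon s^{-1/2}c(s)$. By (3.8) with $(\alpha,\beta)=(\frac34,\frac12)$, the contribution of $G$ to $[W^0]_{L^2L^4,1/2}$ is $O(\epsilon^2)$.

Next, $\||\psi|+|A|\|_{L^\infty L^8}\lesssim\epsilon s^{-3/8}$, so
$$\int_0^\infty\|H\|_{L^2}\,ds\lesssim[\psi_s]_{L^4,1}^2+\epsilon[\psi]_{L^4L^8,\frac14}[\psi_s]_{L^4,1}\lesssim\epsilon^2.$$
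The embedding $\dot H^{1/2}\subset L^4$ and Plancherel's theorem give
$$\int_0^\infty\theta^{-1/2}\|e^{\theta\Delta}g\|_{L^4_x}^2\,d\theta\lesssim\|g\|_{L^2_x}^2.$$
By Minkowski's inequality and $s^{-1/2}\le(s-s')^{-1/2}$, the contribution of $H$ is also $O(\epsilon^2)$. Lemma 3.3 completes the proof. ∎

### 3.4 The connection and dynamical separation

**Proposition 3.1.** *Assume (3.10). Then*
$$\int_0^\infty\|\psi_s\|_{\mathcal M}\|\psi\|_{\mathcal M}\,ds\lesssim\epsilon^2, \tag{3.13}$$
$$\sup_s\|A(s)\|_{L^4}+\|\partial A(0)\|_{L^2}+\|A_t(0)\|_{L^2}\lesssim\epsilon^2. \tag{3.14}$$
*The components $S^c_{ab}$ at $s=0$ are almost constant.*

*Proof.* **Step 1. The connection.** The bound (3.13) follows from (3.11) and Cauchy–Schwarz. By (1.8), (3.9) and Lemma 3.4,
$$\|A(s)\|_{L^4}\lesssim[\psi_s]_{L^\infty L^8,\frac74}[\psi]_{L^4L^8,\frac14}\lesssim\epsilon^2,$$
$$\|A_t(0)\|_{L^2}\lesssim[\psi_s]_{L^4,1}^2+[\psi_s]_{L^\infty L^4,\frac32}[W]_{L^2L^4,\frac12}\lesssim\epsilon^2.$$
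Similarly,
$$\|A_t(s)\|_{L^2L^4}\lesssim\int_s^\infty\big(\|\psi_s\|_{L^4L^8}^2+\|\psi_s\|_{L^\infty}\|W\|_{L^2L^4}\big)\,ds'\lesssim\epsilon^2s^{-1/4}. \tag{3.15}$$

To estimate $\partial A$, put the derivatives of $\widehat R$ in $L^\infty$ and those of $\psi_s,\psi$ in $L^4$. By Lemma 3.2, (3.9) and (3.12),
$$\|\partial^m\widehat R(\psi_s,\psi_j)\|_{L^2}\lesssim\epsilon s^{-(m+1)/2}c(s),\qquad m=0,2.$$
Hence
$$2^k\|P_kA(0)\|_{L^2}\lesssim\epsilon\int_0^\infty\min\big(2^ks^{1/2},\,2^{-k}s^{-1/2}\big)\,c(s)\,\frac{ds}s.$$
Schur's test gives $\|\partial A(0)\|_{L^2}\lesssim\epsilon^2$.

**Step 2. Dynamical separation.** Let $\mathcal T=S^c_{ab}$ and fix $k$. By (3.12), we can choose $s\in[2^{-2k},2^{1-2k}]$ such that
$$\|\psi_s(s)\|_{L^4}\lesssim2^k,\qquad\|W(s)\|_{L^2L^4}\lesssim2^{k/2}.$$
By (1.11), (3.4), (3.12) and (3.14),
$$\|\mathcal T(0)-\mathcal T(s)\|_{L^4}\lesssim\int_0^s\|\psi_s\|_{L^4}\,ds'\lesssim2^{-k},\qquad\|\partial\mathcal T(s)\|_{L^4}\lesssim1.$$
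Since $|\partial_t\mathcal T|\lesssim|\psi_s|+|W|+|A_t|$, the bound (3.15) gives a splitting
$$\partial_t\mathcal T(s)=E_1+E_2,\qquad\|E_1\|_{L^4}\lesssim2^k,\qquad\|E_2\|_{L^2L^4}\lesssim2^{k/2}.$$

Extend $\mathcal T(s)$ to be constant in $t$ on each side of $I$. Let $\mathcal T_k$ be obtained from $P_{\le k-10}\mathcal T(s)$ by applying the multiplier $\chi(2^{10-2k}\tau)$. This function is bounded and has the required Fourier support.

On $I$, the function $\mathcal T(s)-P_{\le k-10}\mathcal T(s)$ is $O(2^{-k})$ in $L^4$. The difference $P_{\le k-10}\mathcal T(s)-\mathcal T_k$ is the convolution in $t$ of $P_{\le k-10}(E_1+E_2)$ with a kernel of $L^1$ norm $O(2^{-2k})$. The part coming from $E_1$ is $O(2^{-k})$ in $L^4$. By Bernstein's inequality, the part coming from $E_2$ is $O(2^{-k})$ in $L^2L^\infty$. ∎

## 4. Estimates along the Schrödinger direction

In Sections 4 and 5 all fields are evaluated at $s=0$, except inside integrals over $s$.

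### 4.1 Control of the nonlinearities

**Lemma 4.1.** *Assume (3.10). If $\phi\in L^\infty H^1$ and $F=(iD_t+D_jD_j)\phi\in L^\infty L^2$, then*
$$\|\phi\|_X\lesssim\|\phi(t_0)\|_{L^2}+\|\mathcal IF\|_X. \tag{4.1}$$
*For $f\in X$ and $g\in X\cap L^\infty H^1$,*
$$\|\mathcal IS(f,D_jg)\|_X+\|\mathcal IS(D_jg,f)\|_X\lesssim\|f\|_X\|g\|_X. \tag{4.2}$$

*Proof.* We have
$$L\phi=F-2A_j\partial_j\phi-(iA_t+\partial_jA_j+A_jA_j)\phi.$$
The right side belongs to $L^1L^2$, so $\|\phi\|_X<\infty$. By (3.14) and (2.2), the last term is $O(\epsilon^2\|\phi\|_X)$ in $L^{4/3}$.

We turn to the magnetic term. By (1.8) and (3.13), for $g\in\mathcal D_l$ and $z\in\mathcal D_k$,
$$\|Agz\|_{L^1}\lesssim\int_0^\infty\|\psi_sg\|_{L^2}\|\psi z\|_{L^2}\,ds\lesssim\epsilon^22^{-(k+l)/2}\|g\|_{X_l}\|z\|_{X_k}.$$
Let $\phi_l=P_l\phi$. For $l\le k$, this estimate gives
$$\|P_k(A_j\partial_j\phi_l)\|_{N_k}\lesssim\epsilon^22^{-|k-l|/2}\|\phi_l\|_{X_l}. \tag{4.3}$$
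For $l>k$, write $A_j\partial_j\phi_l=\partial_j(A_j\phi_l)-(\partial_jA_j)\phi_l$. The first term obeys (4.3), because the outer derivative costs only $2^k$. The second obeys (4.3) by (3.14) and Lemma 2.1.

Schur's test and Proposition 2.1(i) now give $\|\mathcal I(A_j\partial_j\phi)\|_X\lesssim\epsilon^2\|\phi\|_X$. Absorbing the small terms proves (4.1).

For (4.2), write $D_jg=\partial_jg+A_jg$. The term containing $\partial_jg$ is covered by (1.7), Proposition 2.2 and Proposition 3.1. The term containing $A_jg$ is bounded in $L^{4/3}$ by $C\|A\|_{L^4}\|f\|_{L^4}\|g\|_{L^4}$. ∎

### 4.2 Closing the bootstrap

**Proposition 4.1.** *There are constants $\epsilon\gg\epsilon_0>0$ with the following property. Let $u\in C(I;\mathcal H_Q)$ solve (1.1), where $I=[-T,T]$ and $\|\partial u_0\|_{L^2}\le\epsilon_0$. Then (3.10) holds, and every solution $\phi\in L^\infty H^1$ of (1.10) satisfies*
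$$\|\phi\|_{X(I)}\lesssim\|\phi|_{t=0}\|_{L^2}. \tag{4.4}$$
*In particular, $\|\psi\|_{X(I)}\lesssim\|\partial u_0\|_{L^2}$.*

*Proof.* Suppose first that (3.10) holds. By (4.2), the quadratic terms of (1.10) contribute $O(\epsilon\|\phi\|_X)$ to (4.1). The cubic term is $O(\epsilon^2\|\phi\|_X)$ in $L^{4/3}$. For small $\epsilon$ this proves (4.4).

Taking $\phi=\psi_1,\psi_2$, we obtain the implication
$$\|\psi\|_{X([-T',T'])}\le\epsilon\quad\Longrightarrow\quad\|\psi\|_{X([-T',T'])}\le C\epsilon_0\le\epsilon/2.$$
The first condition of (3.10) holds by conservation of energy. Since $L\psi\in L^\infty L^2$, Proposition 2.1(iii) shows that the norm above is continuous in $T'$. It is $O(\epsilon_0)$ at $T'=0$. Hence (3.10) holds on all of $I$. ∎

## 5. Iteration for higher derivatives

Let $\Psi_m$ denote any of the fields $D_{j_1}\cdots D_{j_m}\psi_l$. Let $x_m(I)$ be the largest of their $X(I)$ norms.

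**Proposition 5.1.** *If $\epsilon$ is small, independently of $m$, then the solutions in Proposition 4.1 satisfy*
$$x_m(I)\le C_m(\|\partial u_0\|_{H^m})\qquad\text{for all }m\ge0.$$

*Proof.* We use induction on $m\ge1$. The letter $\Gamma$ denotes a quantity bounded in terms of $m$ and $x_0,\dots,x_{m-1}$.

Apply $D_{j_1}\cdots D_{j_m}$ to (1.10) with $\phi=\psi_l$. To commute derivatives, use
$$[D_\alpha,D_\beta]=\widehat R(\psi_\alpha,\psi_\beta),\qquad\psi_t=iD_j\psi_j+iS(\psi_j,\psi_j).$$
We obtain $(iD_t+D_jD_j)\Psi_m=F_1+F_2+F_3$, where:

- $F_1$ consists of six terms of the form $\pm2S(\Psi_0,D\Psi_m)$ or $\pm2S(D\Psi_m,\Psi_0)$;
- $F_2$ is a sum of terms $S(\Psi_a,\Psi_b)$ with $a,b\ge1$ and $a+b=m+1$;
- $|F_3|\lesssim_m\sum|\Psi_{a_1}|\cdots|\Psi_{a_r}|$, where $r\ge3$ and $\sum_i(a_i+1)=m+3$.

By (4.2), $\|\mathcal IF_1\|_X\le C\epsilon x_m$ with $C$ independent of $m$. For $m=1$, the term $F_2$ obeys the same bound. For $m\ge2$, write the factor of higher order in $F_2$ as a covariant derivative. Both arguments in (4.2) then have order at most $m-1$, so $\|\mathcal IF_2\|_X\le\Gamma$.

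We claim that
$$\|F_3\|_{L^{4/3}}\le C_m\|\psi\|_{L^4}^2\max\|\Psi_m\|_{L^4}+\Gamma. \tag{5.1}$$
For $r=3$ this is Hölder's inequality. For $r\ge4$ we distinguish two cases.

If $m\le2$, the terms are $|\psi|^4$ for $m=1$, and $|\psi|^3|\Psi_1|$ and $|\psi|^5$ for $m=2$. They satisfy (5.1), because the Kato and Gagliardo–Nirenberg inequalities give
$$\||\psi|^2\|_{L^4_x}\lesssim\|\psi\|_{L^2_x}\|D\psi\|_{L^4_x}.$$

If $m\ge3$, put the three factors of highest order in $L^4$. Each remaining factor has order $a\le(m-1)/4$, so $a+2\le m-1$. By the Kato and Sobolev inequalities, it is bounded in $L^\infty$ by $\Gamma$. This proves (5.1).

Hypothesis (3.10) holds on every subinterval $I'\subset I$. For $t_0\in I'$, Lemma 4.1 therefore gives
$$x_m(I')\lesssim\max\|\Psi_m(t_0)\|_{L^2}+C_m\|\psi\|_{L^4(I')}^2\max\|\Psi_m\|_{L^4(I')}+\Gamma. \tag{5.2}$$
Divide $I$ into $O_m(1)$ intervals on which $C_m\|\psi\|_{L^4}^2$ is small. Applying (5.2) successively, starting from $t=0$, bounds $\Psi_m$ in $L^\infty L^2\cap L^4$ on $I$. One more application with $I'=I$ bounds $x_m(I)$.

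Finally, the quantities $\sum_{a\le m}\|\Psi_a\|_{L^2_x}$ and $\|\partial u\|_{H^m}$ control each other. Indeed, $\Psi_m$ and $\partial^{m+1}u$ differ by products of lower-order factors. Each such factor is controlled in $L^p_x$ for all $2\le p<\infty$ by the Kato and Sobolev inequalities. ∎

## 6. Proof of Theorems 1.1 and 1.2

### 6.1 Global regularity and uniform bounds

Let $u_0\in\mathcal H_Q$ satisfy $\|\partial u_0\|_{L^2}\le\epsilon_0$. Proposition B.1 gives a unique local solution. By Proposition 5.1, $\|\partial u(t)\|_{H^m}$ stays bounded for every $m$, independently of the time interval. The local existence time depends only on $\|\partial u\|_{H^4}$, so $u$ is global.

Proposition 4.1 and (2.2) give the $L^4$ bound in (1.4). The only part of (1.4) still missing is the bound for $\|u-Q\|_{L^2}$. It follows from (1.6) with $\tilde u=Q$.

### 6.2 Well-posedness

As in [Ta, BIKT], we integrate the linearized estimate along a path of data. Let $u_0,\tilde u_0\in\mathcal H_Q$ have gradients of norm less than $\epsilon_*$, and let $d=\|u_0-\tilde u_0\|_{L^2}>0$.

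Run the heat flow from both maps up to time $s=d^2$. By Lemma 3.1, these two paths have $L^2$ length $O(\epsilon_*d)$. Their endpoints $v,\tilde v$ satisfy
$$\|v-\tilde v\|_{L^2}\lesssim d,\qquad\|\partial^2(v-\tilde v)\|_{L^2}\lesssim\epsilon_*/d.$$
Hence $\|v-\tilde v\|_{L^\infty}\lesssim\epsilon_*^{1/2}$, and the segment from $v$ to $\tilde v$ can be projected onto $\mathcal N$. We obtain a piecewise smooth path $u_0^\lambda\in\mathcal H_Q$, $0\le\lambda\le1$, from $u_0$ to $\tilde u_0$, with
$$\|\partial u_0^\lambda\|_{L^2}\le C\epsilon_*,\qquad\int_0^1\|\partial_\lambda u_0^\lambda\|_{L^2}\,d\lambda\lesssim d.$$
We fix $\epsilon_*$ so that $C\epsilon_*\le\epsilon_0$.

Let $u^\lambda$ be the corresponding solutions. On $[-T,T]$, Proposition B.1 and (1.2) show that $\lambda\mapsto u^\lambda-Q$ is Lipschitz into $L^\infty H^1\cap W^{1,\infty}H^{-1}$. It is therefore differentiable almost everywhere as a map into the Hilbert space $L^2H^1\cap H^1H^{-1}$, which embeds in $C_tL^2$.

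The derivative is a tangent field in $L^\infty H^1$. It solves (1.9) with initial value $\partial_\lambda u_0^\lambda$. By (4.4),
$$\|\partial_\lambda u^\lambda\|_{L^\infty L^2}\lesssim\|\partial_\lambda u_0^\lambda\|_{L^2}.$$
Integration in $\lambda$ proves (1.6).

The set $\mathcal H_Q$ is dense in $H^1_Q$ [SU]. Thus (1.6) defines an extension $\Phi_t$ of the solution map, which still satisfies (1.6) and is continuous in $t$ with values in $L^2$. By weak lower semicontinuity, $E(\Phi_tu_0)\le E(u_0)$. The group law passes to the limit by (1.6). Applying $\Phi_{-t}$ then shows that $E(\Phi_tu_0)=E(u_0)$.

If $u_0^\nu\to u_0$ in $H^1$ and $t_\nu\to t$, then $\Phi_{t_\nu}u_0^\nu\to\Phi_tu_0$ in $L^2$, and the energies converge. The convergence therefore holds in $H^1$. This proves Theorem 1.2.

### 6.3 Asymptotic behavior

By (1.2) and (1.4), the function $t\mapsto\|\partial u(t)\|_{L^4_x}^4$ is integrable and uniformly continuous. So it tends to zero as $|t|\to\infty$. It follows that
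$$\|u(t)-Q\|_{L^\infty}\lesssim\|u(t)-Q\|_{L^2}^{1/3}\|\partial u(t)\|_{L^4}^{2/3}\to0.$$

Lemma 3.3 at a fixed time and (3.1) give $\|\psi_s(s,t)\|_{L^\infty_x}\lesssim s^{-3/4}\|\partial u(t)\|_{L^4_x}$. For $s\ge1$, (3.3) gives the bound $Cs^{-3/2}$, uniformly in $t$. Regard the frame as a collection of vectors in $\mathbb R^K$. Then $|\partial_s\mathbf e|\lesssim|\psi_s|$, and dominated convergence yields
$$\|\mathbf e(0,t)-\mathbf e^\infty\|_{L^\infty_x}\lesssim\int_0^\infty\|\psi_s(s,t)\|_{L^\infty_x}\,ds\to0.$$

By Proposition 4.1, $e^{-it\Delta}\psi(0,t)$ has finite 2-variation on $\mathbb R$. It therefore has limits $\psi^\pm$ in $L^2$. Identifying $T_Q\mathcal N$ with $\mathbb C^n$ through $\mathbf e^\infty$, we conclude that
$$\|\partial_ju(t)-e^{it\Delta}\psi_j^\pm\|_{L^2}\to0\qquad\text{as }t\to\pm\infty.$$
The functions $e^{-it\Delta}\pi_Q(u(t)-Q)$ are bounded in $L^2$, and their gradients converge to $\psi^\pm$. Hence $\psi^\pm=\partial f_\pm$ for some $f_\pm\in H^1$. This proves (1.5) and completes the proof of Theorem 1.1. ∎

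## Appendix A. The bilinear estimate

*Proof of Lemma 2.1.* By the definition of $X_k$, it suffices to prove the estimate with $\mathfrak m(f)\mathfrak m(g)$ on the right. Normalize $\mathfrak m(f),\mathfrak m(g)\le1$. If $|k-l|\le10$, use the $L^4$ bound in (2.1).

Otherwise, assume $l<k-10$. After splitting $g$ by smooth multipliers and possibly exchanging the coordinates, we may assume that $|\xi_1|\ge2^{k-3}$ on its Fourier support. Define
$$\rho_f=\int|f|^2dx_2,\qquad p_f=2\int\operatorname{Im}(\bar f\partial_1f)\,dx_2,\qquad e_f=4\int|\partial_1f|^2dx_2-\partial_1^2\rho_f.$$
With $F=Lf$, direct differentiation gives
$$\partial_t\rho_f+\partial_1p_f=2\int\operatorname{Im}(\bar fF)\,dx_2,\qquad\partial_tp_f+\partial_1e_f=2\int\operatorname{Re}(\bar F\partial_1f-\bar f\partial_1F)\,dx_2.$$
On $f$ and $F$, the operator $\partial_1$ is a convolution with a kernel of $L^1$ norm $O(2^l)$. By the definition of $\mathfrak m$, the two right sides are $O(1)$ and $O(2^l)$ in $L^1_{t,x_1}$. The same statements hold for $g$, with $k$ in place of $l$.

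Consider
$$M(t)=\iint_{x_1>y_1}\big(p_f(x_1)\rho_g(y_1)-\rho_f(x_1)p_g(y_1)\big)\,dx_1dy_1.$$
We have $|M(t)|\lesssim2^k$. Up to an error that is $O(2^k)$ in $L^1_t$, the derivative $M'(t)$ equals
$$\int(e_f\rho_g+\rho_fe_g-2p_fp_g)\,dx_1=4\iiint\big|\partial_{x_1}\big(f(x_1,x_2)\overline{g(x_1,y_2)}\big)\big|^2dx_1dx_2dy_2.$$
To verify this identity, integrate the terms containing $\partial_1^2\rho$ by parts and expand the square.

The product inside the last integral has $x_1$-frequency at least $2^{k-4}$ in absolute value. Integrating in time, we obtain
$$\int_I\int\rho_f\rho_g\,dx_1dt\lesssim2^{-k}.$$
Bernstein's inequality in $x_2$ gives $\sup_{x_2}|f|^2\lesssim2^l\rho_f$. Thus $\|fg\|_{L^2}^2\lesssim2^{l-k}$. ∎

## Appendix B. The local theory

Chihara's theorem [C, Theorem 1], applied to a flat 2-torus, gives the following. For any compact almost Hermitian target, smooth data generate a unique smooth solution of (1.1), on a time interval depending only on the torus and the $H^8$ norm of the data. We deduce the version needed on the plane.

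**Proposition B.1.** *If $u_0\in\mathcal H_Q$ has small energy, then (1.1) has a solution in $C([-T,T];\mathcal H_Q)$, where $T>0$ depends only on $\|\partial u_0\|_{H^4}$. Any two solutions in $C(I;\mathcal H_Q)$ satisfy*
$$\|u-\tilde u\|_{L^\infty H^1}\le C\|u(t_0)-\tilde u(t_0)\|_{H^1},$$
*where $C$ depends only on $|I|$ and on the $L^\infty H^4$ norms of $\partial u$ and $\partial\tilde u$.*

*Proof.* We first prove estimates that are uniform on square tori of side at least one. Put $V_0=u$ and $V_{q+1}=\mathbb J(u)\Delta V_q$. By (1.2),
$$\partial_tV_q=\mathbb J\Delta V_q+\mathcal R_q,\qquad\mathcal R_0=0,\qquad\mathcal R_{q+1}=\mathbb J\Delta\mathcal R_q+(\partial_t\mathbb J)\Delta V_q.$$
By induction, $\mathcal R_q$ is a sum of monomials $B(u)\partial^{a_1}u\cdots\partial^{a_r}u$ of total order $2q+2$, in which at least two of the $a_i$ are at least $2$.

Let $\kappa=\|\partial u\|_{W^{1,\infty}}$. Since $\mathbb J$ is skew, Moser's product inequality applied to $\partial^2u$ gives
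$$\Big|\frac d{dt}\|\partial V_q\|_{L^2}^2\Big|\le2\|\partial V_q\|_{L^2}\|\partial\mathcal R_q\|_{L^2}\le C_q(\kappa)\|\partial V_q\|_{L^2}\|\partial u\|_{H^{2q}}. \tag{B.1}$$

For $q\ge1$, both $\partial V_q-\mathbb J^q\partial\Delta^qu$ and $(1-\pi_u)\partial\Delta^qu$ are sums of monomials of total order $2q+1$ with at least two factors. Also $|\mathbb J^qz|=|\pi_uz|$. By Moser's inequality, these monomials are bounded in $L^2$ by $C_q(\kappa)\|\partial u\|_{H^{2q-1}}$. Interpolation then gives
$$\|\partial u\|_{H^{2q}}\le C_q(\kappa)\big(\|\partial V_q\|_{L^2}+\|\partial u\|_{L^2}\big). \tag{B.2}$$

For $q=2$ we use instead the Gagliardo–Nirenberg inequality
$$\|\partial^au\|_{L^{10/a}}\lesssim\|\partial u\|_{L^2}^{1-a/5}\|\partial u\|_{H^4}^{a/5},\qquad1\le a\le4.$$
It bounds the monomials by $C\|\partial u\|_{L^2}\|\partial u\|_{H^4}$. As the energy is small and conserved, (B.2) holds for $q=2$ with a constant independent of $\kappa$.

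Since $\kappa\lesssim\|\partial u\|_{H^4}$, the inequality (B.1) with $q=2$ closes on a time interval depending only on $\|\partial u_0\|_{H^4}$. On that interval, (B.1), (B.2) and Gronwall's inequality bound all higher norms. The bound $|\partial_tu|\le|\Delta u|$ controls $\|u-Q\|_{L^2}$.

Now approximate $u_0$ in $\mathcal H_Q$ by maps equal to $Q$ outside large balls, and regard these as maps on large tori. Chihara's theorem and the uniform estimates give solutions on a common time interval. A subsequence converges locally to the required solution on the plane.

Finally, the difference $w=u-\tilde u$ solves
$$\partial_tw=\mathbb J(u)\Delta w+(\mathbb J(u)-\mathbb J(\tilde u))\Delta\tilde u.$$
Pair this equation with $w-\Delta w$, use the skewness of $\mathbb J$, and integrate by parts. This gives $|\frac d{dt}\|w\|_{H^1}^2|\le C\|w\|_{H^1}^2$, and the difference estimate follows. ∎
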